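\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\tr}{\operatorname{tr}}
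\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\OrderExt}{\operatorname{OrderExt}}
\newcommand{\Ka}{\overline{K}{}_1^{\mathrm{alg}}}

\title{The range of the invariant for amenable group actions\\
on stably finite $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Strongly outer actions of a countable amenable group $G$ on unital stably
finite classifiable $C^*$-algebras are determined by their
$KK^G$-classes, their actions on traces and a pairing between the two.
We determine the range of this invariant.
Every action of $G$ on a metrizable Choquet simplex occurs, and it can be
combined with the $KK^G$-class of any separable nuclear $G$-algebra
satisfying the UCT and with any unit-preserving pairing.
As applications, we show that every outer action on $\cO_\infty$ comes from
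an action on the Jiang-Su algebra, and we find the range of Matui's
$\OrderExt$ invariant for $\Z^2$-actions on simple AF algebras.
\end{abstract}

\section{Introduction}

A countable amenable group has only one outer action on the hyperfinite
II$_1$ factor, up to cocycle conjugacy \cite{O}.
On a simple $C^*$-algebra it usually has many, and so a classification has
to supply both a complete invariant and the list of its values.
In the absence of a group, the list is due to Effros, Handelman and Shen
\cite{EHS} for AF algebras and to Elliott \cite{E} for general stably finite
algebras.
For actions on Kirchberg algebras, Gabe and Szab\'o \cite{GS} proved that
equivariant $KK$-theory is a complete invariant, and Meyer \cite{Me} showed
that every nuclear $KK^G$-class occurs.

In the stably finite case, Katsura and Matui \cite{KM} settled both questions
for $\Z^2$-actions on UHF algebras.
Matui \cite{M} classified uniformly outer locally $KK$-trivial
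$\Z^2$-actions on simple AF algebras with unique trace by an element of an
$\OrderExt$ group, and left its range open \cite[Remark 6.7]{M}.
Matui and Sato \cite{MS} extended this classification to cocycle actions.
Recently Gardella \cite{Ga} gave a complete invariant for strongly outer
actions of all countable amenable groups on unital stably finite classifiable
algebras.
It consists of the $KK^G$-class of the algebra $A$, the unit, the action on
the trace simplex, and a pairing, namely the $KK^G$-class of the inclusion of
$A$ in its uniform tracial completion.
In this article we prove the existence theorem that goes with it.
Meyer's construction is of no direct use here, because it produces purely
infinite algebras.
Suzuki \cite{Su} has realized certain $KK^G$-classes on stably projectionless
algebras by a related method.

Our main results are Theorem \ref{simplex} and Theorem \ref{range}.
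The first says that every action of $G$ on a metrizable Choquet simplex is
induced by a strongly outer action on a simple AF algebra $M$.
The second says that, for any classifiable $G$-algebra $M$, any separable
nuclear $G$-algebra $C$ with the UCT and any factorization
$\C\to C\to\overline M$ of the unit in $KK^G$, there is a strongly outer
action on a classifiable algebra with the $KK^G$-class of $C$, the traces of
$M$ and the given pairing.
The group may have torsion and the simplex is arbitrary.
The proofs do not use \cite{Ga}.
In the last section we make the result explicit for trace-fixing actions of
torsion-free groups and answer Matui's question (Theorem \ref{Z2range}).

Sections 3 and 4 treat pairings which come from $KK^G(C,M)$.
We glue $M$ to a Kirchberg algebra to get a non-simple algebra with the right
invariant, and deform its identity map to an almost multiplicative map which
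is almost isometric in every quotient.
The deformation adapts Voiculescu's proof of the homotopy invariance of
quasidiagonality \cite{V} (compare \cite{DP}).
Inserting it on pieces of small trace, as Goodearl \cite{Go} does with point
evaluations, we obtain a simple generalized inductive limit in the sense of
\cite{BK}.
Section 5 shows that every pairing is of this special kind after $M$ is
enlarged.
One step there is an equivariant form of the construction, by Kishimoto and
Kumjian \cite{KK}, of automorphisms with prescribed rotation maps.

\section{Preliminaries}

Throughout, $G$ is a countable discrete amenable group, and
$1\in G_1\subset G_2\subset\cdots$ are finite symmetric sets with union $G$.
A $G$-algebra is a $C^*$-algebra with an action of $G$, written
$a\mapsto g(a)$.
The Jiang-Su algebra $\cZ$, the universal UHF algebra $\cQ$, the algebra
$\cO_\infty$ and the compact operators $\K$ carry the trivial action.
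For a unital algebra $B$ we give $B^{\otimes G}$ the Bernoulli action, and we
put $\cZ_G=\cZ^{\otimes G}$.
All finite or countable tensor powers of $\cZ_G$ are equivariantly isomorphic
to $\cZ_G$.
We write $A^\infty=\ell^\infty(\N,A)/c_0(\N,A)$.

We call $A$ \emph{classifiable} if it is unital, simple, separable, nuclear
and $\cZ$-stable, satisfies the UCT and has a tracial state.
The UCT is always meant non-equivariantly.
A unique trace is denoted by $\tr$, and the image of $x\in K_0(A)$ in
$\Aff(T(A))$ by $\hat x$.
The uniform tracial completion $\overline A$ is obtained by completing the
unit ball of $A$ in the norm $\|a\|_2=\sup_{\tau\in T(A)}\tau(a^*a)^{1/2}$.
If $A$ is classifiable, then projections in $M_n(\overline A)$ which agree on
$T(A)$ are equivalent \cite{TC}.
An action is strongly outer if every $g\ne1$ is outer on $\pi_\tau(A)''$ for
every $g$-invariant $\tau\in T(A)$.
This holds for any action of the form $A\otimes\cZ_G$.

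Kasparov products are written as compositions.
For a non-separable $B$, the group $KK^G(A,B)$ is the inductive limit over
the separable invariant subalgebras of $B$.
For unital $B$, $[1_B]\in KK^G(\C,B)$ is the class of the unit map.
If $\rho$ is a class with values in $B$ or $\overline B$, then $\rho\otimes1$
denotes its image under the first factor embedding into $B\otimes N$ or
$\overline{B\otimes N}$.
A cocycle morphism $(\phi,u)$ is a $*$-homomorphism $\phi$ together with a
unitary cocycle $u$ such that $\phi\circ g=\Ad u_g\circ g\circ\phi$.
It has a class in $KK^G$, functorially.
The class of the unit map with the cocycle $u$ is written $[u]$.
The class $[1_{\cZ_G}]$ is invertible \cite[Section 6]{Sz}.

We shall use the following three theorems.

\begin{thm}[{\cite{HK}, \cite[Theorem 8.5]{MN}}]\label{HK}
A class in $KK^G(A,B)$, with $A$ and $B$ separable, is invertible if its
restriction to each finite subgroup is invertible.
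\end{thm}

For a finite group, an extension with separable nuclear quotient has an
equivariant completely positive contractive splitting.
Hence an equivariant surjection of separable nuclear $G$-algebras is a
$KK^G$-equivalence if its kernel is $KK^H$-contractible for all finite
subgroups $H$.

\begin{thm}[{\cite{Me}, \cite[Theorem B and Sections 5, 6]{GS}}]\label{GS}
\begin{enumerate}
\item Every separable nuclear $G$-algebra is $KK^G$-equivalent to a Kirchberg
algebra $B\otimes\K$ with an outer action, and every element of
$KK^G(\C,B\otimes\K)$ is the class of a cocycle embedding.
\item Let $A$ be a unital separable nuclear $G$-algebra and $B$ a unital
Kirchberg algebra with an outer action.
Every $x\in KK^G(A,B)$ with $x\circ[1_A]=[1_B]$ is the class of a unital
cocycle embedding, unique up to asymptotic unitary equivalence.
In particular, a cocycle $u$ with $[u]=[1_B]$ satisfies
$u_g=\lim_tv_tg(v_t^*)$ for a continuous path of unitaries $v_t$.
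\item Outer actions on unital Kirchberg algebras which admit a
unit-preserving $KK^G$-equivalence are cocycle conjugate.
\end{enumerate}
\end{thm}

The Hausdorffized unitary algebraic $K_1$-group fits into a natural exact
sequence
\begin{equation}\label{Thomsen}
0\to\Aff(T(A))/\overline{\{\hat x\mid x\in K_0(A)\}}\to\Ka(A)\to K_1(A)\to0 .
\end{equation}
If $A$ is $\cQ$-stable, these groups are $\Q$-vector spaces and $K$-theory
with finite coefficients vanishes.

\begin{thm}[{\cite[Theorems A and B]{CGSTW}}]\label{class}
Every isomorphism between the Elliott invariants of classifiable algebras is
induced by an isomorphism.
Unital embeddings between $\cQ$-stable classifiable algebras, up to
approximate unitary equivalence, correspond bijectively to systems of
homomorphisms on $K_0$, $K_1$, $\Ka$ and $\Aff(T(\cdot))$ which preserve the
units, are positive and linear on $\Aff(T(\cdot))$, and are compatible with
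$x\mapsto\hat x$ and with \eqref{Thomsen}.
\end{thm}

Finite subgroups will be handled by the following commutative $G$-algebra.
Let $S=C(\prod_FF)$, where $F$ runs over the non-empty finite subsets of $G$
and $(gx)(F)=g\,x(g^{-1}F)$.
It is the diagonal of the monotracial $G$-algebra
$U_S=\bigotimes_FB(\ell^2(F))$.
There is also a unital equivariant $*$-homomorphism
\begin{equation}\label{StoR}
S\to\overline{\cZ_G}.
\end{equation}
Indeed, $\cZ$ contains a positive contraction whose distribution is Lebesgue
measure \cite[Theorem 2.1]{R}, so that
$L^\infty([0,1]^G)\subset\overline{\cZ_G}$, and almost every point of
$[0,1]^G$ selects in each $F$ the element at which it is smallest.

\begin{lem}\label{vanish}
Let $X$ and $B$ be separable $G$-algebras such that $KK_*(X,B\otimes C(Y))=0$
for all totally disconnected compact metrizable spaces $Y$.
Then $KK^G_*(X,B\otimes S)=0$.

Consequently, if $C$ is a separable $G$-algebra with the UCT and $B\to B'$ is
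an equivariant $*$-homomorphism of arbitrary $G$-algebras which is bijective
on $K_*$, then $KK^G(C,B\otimes S)\to KK^G(C,B'\otimes S)$ is bijective.
\end{lem}
\begin{proof}
Let $H$ be a finite subgroup.
The map $x\mapsto x(H)$ shows that, as an $H$-algebra, $S$ is induced from
the trivial subgroup, say from $C(Y)$.
Frobenius reciprocity gives
\[
KK^G_*(c_0(G/H)\otimes X,B\otimes S)=KK^H_*(X,B\otimes S)
=KK_*(X,B\otimes C(Y))=0.
\]
We now use a phantom tower, as in \cite{Me2}.
Put $X_0=X$ and complete the sum of the counits
$\bigoplus_Hc_0(G/H)\otimes X_n\to X_n$ to an exact triangle with third term
$X_{n+1}$.
Each $X_n$ satisfies the hypothesis, and so $X_n\to X_{n+1}$ induces a
bijection on $KK^G_*(\cdot,B\otimes S)$.
The counit for $H$ has a right inverse in $KK^H$, and so $X_n\to X_{n+1}$
vanishes in $KK^H$.
By Theorem \ref{HK} the homotopy colimit of the $X_n$ is zero, and the Milnor
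sequence gives the first assertion.
For the second, any separable part of $B\to B'$ is contained in a separable
invariant one which is bijective on $K_*$.
Apply the first assertion to its mapping cone.
\end{proof}

\section{A non-simple model}

An $(F,K,\ep)$-morphism between unital $G$-algebras is a unital completely
positive (u.c.p.) map $\psi$ such that $\|\psi(xy)-\psi(x)\psi(y)\|<\ep$ and
$\|\psi(g(x))-g(\psi(x))\|<\ep$ for $x,y\in F$ and $g\in K$.
An approximate morphism is a sequence which eventually consists of
$(F,K,\ep)$-morphisms, for all finite $F$, $K$ and all $\ep>0$.

\begin{lem}\label{absorb}
Let $M$ be a unital simple separable $G$-algebra with an outer action and let
$(\sigma,U)$ be a unital covariant representation on a separable Hilbert
space $H$.
There is an equivariant $*$-homomorphism $\iota:\K(H)\to(M\otimes\K)^\infty$,
isometric along every subsequence, such that
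$\iota(\sigma(m)k)=(m\otimes1)\iota(k)$.
\end{lem}
\begin{proof}
Let $\Sigma$ be the set of states $\chi$ of $M\rtimes G$ for which there are
finite columns $c_j$ over $M$ with $c_j^*c_j=1$ and
\[
\|c_j^*\,m\,g(c_j)-\chi(m\lambda_g)1\|\to0\quad\forall m\in M,\ g\in G.
\]
It is weak$*$ closed, and it is convex because columns can be stacked.
If $x=\sum m_g\lambda_g$ is a finite sum with $\chi(x^*x)=1$, then the columns
$\sum m_gg(c_j)$, normalized, show that $\chi(x^*\cdot x)\in\Sigma$.

We check that $\Sigma$ is non-empty.
Let $\omega$ be a pure state of $M$, and fix finite sets $F\subset M$,
$K\subset G\setminus\{1\}$ and $\ep>0$.
By excision \cite{AAP} there is a positive $b$ of norm one with
$\|bmb-\omega(m)b^2\|<\ep$ for $m\in F$.
Given $m\in F$ and $g\in K$, Kishimoto's lemma \cite[Lemma 1.1]{K} provides a
positive $b'$ of norm one in the hereditary subalgebra generated by
$(b-1+\ep)_+$ with $\|b'mg(b')\|<\ep$.
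Repeat this with $b'$ in place of $b$ until all pairs $(m,g)$ are treated,
and let $b''$ be the last element obtained.
Since $M$ is simple, there is a column $c$ with entries in
$\overline{(b''-1+\ep)_+M}$ and $c^*c=1$.
Each of the elements $b,b',\dots,b''$ moves $c$ by at most $\ep$.
Thus the state $m\lambda_g\mapsto\delta_{g,1}\omega(m)$ is in $\Sigma$.

As $M\rtimes G$ is simple \cite{K}, $\Sigma$ contains the vector states of a
faithful representation, and hence all states.
If $H$ has a cyclic unit vector $\xi_0$, choose $(c_j)$ for its state.
Then $\sigma(m)U_g\xi_0\mapsto(mg(c_j))_j$ extends to an equivariant
$M$-linear map $a$ from $H$ to the bounded sequences in $\ell^2\otimes M$
modulo null sequences, with $a(\xi)^*a(\eta)=\langle\xi,\eta\rangle1$.
In general we take a direct sum of such maps.
Put $\iota(|\xi\rangle\langle\eta|)=a(\xi)a(\eta)^*$.
\end{proof}

\begin{lem}\label{cone}
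Let $N$ be a unital separable nuclear $G$-algebra, and let $M\subset N$ be a
unital simple nuclear invariant subalgebra on which the action is outer.
Put $P=\{f\in C([0,1],N)\mid f(0)\in M\}$.
There is an approximate morphism $\Psi_j:P\to C([0,1],M\otimes\cZ)$ such that
$\Psi_j(f)(0)=f(0)\otimes1$ and
\[
\|((\ev_1\circ\Psi_j)\otimes\id_B)(y)\|\to\|y\|
\]
for every $C^*$-algebra $B$ and every $y\in P\otimes B$.
\end{lem}
\begin{proof}
Take a faithful covariant representation $(\sigma,U)$ of $N$ on $H$ and an
approximate unit $h=(h_j)$ of $\K(H)$ which is quasicentral for $\sigma(N)$
and $U_G$.
The formula $a\otimes x\mapsto a(h)\sigma(x)$ defines an equivariant
$M$-linear $*$-homomorphism $C_0((0,1],N)\to\K(H)^\infty$, and a sequence
representing the image of $f$ converges strongly to $\sigma(f(1))$.
Lemma \ref{absorb} and a diagonal argument give an equivariant $M$-linear
$*$-homomorphism $k:C_0((0,1],N)\to(M\otimes\K)^\infty$ with
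$\|k(f)\|\ge\|f(1)\|$ along every subsequence.
Therefore
\[
f\mapsto f(0)\otimes1+k(f-f(0))
\]
is a unital equivariant $*$-homomorphism $P\to(M\otimes(\K+\C1))^\infty$.
Lift it by the Choi-Effros theorem and compress by sufficiently large finite
rank projections.
We obtain an approximate morphism $\psi_j:P\to M\otimes M_{n_j}$ such that
$\|\psi_j(m)-m\otimes1\|\to0$ for constant functions $m\in M$, and such that
$\liminf_j\|\psi_j(f)\|=0$ implies $f(0)=f(1)=0$.

Put $f_s(t)=f(st)$.
Define a function on $[-1,1]$ to be $\psi_j(f_s)$ at $s\in[0,1]$, to be
$f(0)\otimes1$ at $-1$, and to be affine on $[-1,0]$.
This gives an approximate morphism $\psi_j':P\to M\otimes C_j$, where
$C_j=\{a\in C([-1,1],M_{n_j})\mid a(-1)\in\C\}$.
Along every subsequence it induces an injective $*$-homomorphism.
So does $\psi'_j\otimes\id_B$, because a non-zero ideal of $P\otimes B$
contains a non-zero elementary tensor.
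Hence $\psi_j'\otimes\id_B$ is asymptotically isometric.
Contracting $[-1,1]$ to $-1$ joins $\psi'_j$ to $f\mapsto f(0)\otimes1$.
Finally $C_j$ embeds unitally in the dimension drop algebra
$I(n_j,n_j+1)$, and so in $\cZ$ \cite{JS}.
\end{proof}

We put $\cD=C([0,1],\cZ)$.

\begin{prop}\label{model}
Let $M$ be a classifiable $G$-algebra with an outer action and $C$ a separable
nuclear $G$-algebra.
Let $e\in KK^G(\C,C)$ and $\rho\in KK^G(C,M)$ satisfy $\rho\circ e=[1_M]$.
There are a unital separable nuclear $G$-algebra $E$, an equivariant
surjection $q:E\to M$ and an invertible $\kappa_0\in KK^G(C,E)$ with the
following properties.
\begin{enumerate}
\item $\kappa_0\circ e=[1_E]$ and $[q]\circ\kappa_0=\rho$.
\item Every tracial state of $E$ factors through $q$.
\item For any $C^*$-algebra $B'$, finite sets $F\subset E$, $K\subset G$,
$\cY\subset E\otimes B'$ and $\ep>0$, there is an $(F,K,\ep)$-morphism
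$\Theta:E\to E\otimes\cD$ such that $\Theta(x)(0)=x\otimes1$ for all $x$, and
\[
\|(\phi\otimes\id)(\Theta\otimes\id)(y)\|>\|y\|-\ep
\]
for all $y\in\cY$ and all non-zero representations $\phi$ of $E$.
\end{enumerate}
\end{prop}
\begin{proof}
By Theorem \ref{GS} (1) we may replace $C$ by a stable Kirchberg algebra and
represent $e$ by a projection which is fixed by a cocycle perturbation of the
action.
Cutting down, we may assume that $C$ is a unital Kirchberg algebra $B$ with an
outer action and that $e=[1_B]$.

Put $N=M\otimes\cO_\infty$.
Its action is outer and $M\subset N$ is a $KK^G$-equivalence.
By Theorem \ref{GS} (2), $\rho\otimes1$ is the class of a unital cocycle
embedding $(\psi,u):B\to N$.
Since $[u]=[1_N]$, there are unitaries $v_t$, continuous in $t\in[0,1)$, with
$u_g=\lim_{t\to1}v_tg(v_t^*)$.
After conjugating $(\psi,u)$ we have $v_0=1$.
Put $u^t_g=v_tg(v_t^*)$ for $t<1$, $u^1=u$, and $\beta^t_g=\Ad u_g^t\circ g$.
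Define
\[
E=\{f\in C([0,1],N)\mid f(0)\in M,\ f(1)\in\psi(B)\},\qquad
g(f)(t)=\beta_g^t(f(t)),
\]
and $q=\ev_0$.
The surjection $q_1=\psi^{-1}\circ\ev_1:E\to B$ is equivariant.
Conjugation by $v_t^*$ identifies its kernel with the mapping cone of
$M\subset N$, so $q_1$ is a $KK^G$-equivalence.
The homotopy $(\ev_t,u^t)$ of cocycle morphisms $E\to N$ shows that
$[q]=\rho\circ[q_1]$.
Thus $\kappa_0=[q_1]^{-1}$ satisfies (1).
Neither $C_0((0,1),N)$ nor $B$ has a tracial state, which gives (2).

For (3), put $w_t=v_{\min\{t,t_0\}}$, and extend $w$ to $[-1,2]$ so that it is
constant on $[-1,0]$ and on $[1,2]$.
Choose $t_0<1$ so close to $1$ that $\|u_g^t-w_tg(w_t^*)\|$ is as small as we
need, for all $t\in[0,1]$ and $g\in K$.
Then $\Ad(w_tw_r^*)$ almost intertwines $\beta^r_g$ and $\beta^t_g$ in norm,
uniformly in $r$ and $t$.
Apply Lemma \ref{cone} to $M\subset(N,\beta^0)$ and to
$\psi(B)\subset(N,\beta^1)$, and call the resulting maps $\Psi^0_j$ and
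$\Psi^1_j$.
The formulas
\[
f^0(t)=\Ad(w_0w_t^*)(f(t)),\qquad f^1(t)=\Ad(w_1w_{1-t}^*)(f(1-t))
\]
embed $E$ in their domains, almost equivariantly.
For $f\in E$ define $\tilde f\in C([-1,2],N\otimes\cZ)$ by
\[
\tilde f(-t)=\Psi_j^0(f^0)(t),\quad \tilde f(t)=f(t)\otimes1,\quad
\tilde f(1+t)=\Psi_j^1(f^1)(t)\qquad(0\le t\le1).
\]
Let $r_0(t)=t$, $r_{1/2}(t)=\max\{-1,6t-4\}$ and $r_1(t)=\min\{2,6t-1\}$, and
interpolate affinely in $s$ to get maps $r_s:[0,1]\to[-1,2]$.
Since $r_s(0)\le0$ and $r_s(1)\ge1$, the formula
\[
\Theta(f)(s)(t)=\Ad(w_tw_{r_s(t)}^*)\bigl(\tilde f(r_s(t))\bigr)
\]
defines a u.c.p.\ map $E\to C([0,1],E\otimes\cZ)$ with
$\Theta(f)(0)=f\otimes1$.
It is an $(F,K,\ep)$-morphism when $j$ is large.

The fibres $M$, $N$ and $\psi(B)$ of $E$ are simple.
So the kernel of a non-zero representation $\phi$ is contained in that of some
$\ev_t$, and it suffices to treat $\phi=\ev_t$.
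If $t\le1/2$, then $\Theta(f)(1/2)(t)$ is a fixed unitary conjugate of
$\Psi^0_j(f^0)(1)$.
If $t\ge1/2$, then $\Theta(f)(1)(t)$ is a fixed unitary conjugate of
$\Psi^1_j(f^1)(1)$.
The required inequality for large $j$ now follows from Lemma \ref{cone}.
\end{proof}

\section{Passing to a simple algebra}

We keep the notation of Proposition \ref{model}.
We are going to choose u.c.p.\ maps $\Theta_n:E\to E\otimes\cD_n$ as in (3)
there, where the $\cD_n$ are copies of $\cD$.
Identity maps on further tensor factors are suppressed.
We write $\cD_{k,n}=\cD_{k+1}\otimes\dots\otimes\cD_n$ and
\[
\Theta_{k,n}=\Theta_n\circ\dots\circ\Theta_{k+1}:E\to E\otimes\cD_{k,n}.
\]
Fix a dense sequence $(y_i)$ in $E\otimes\cZ$ containing a dense subset of
$E\otimes1$, and put
\[
\cY_n=\{\Theta_{k,n}(y_i)\mid0\le k\le n,\ i\le n\}
\subset E\otimes\cD_{0,n}\otimes\cZ .
\]
By induction we choose $\Theta_n$, increasing finite sets $F_n\subset E$ with
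dense union, and numbers $\delta_n\downarrow0$ such that the following hold.
\begin{itemize}
\item[(a)] $\Theta_{k,n}$ is an $(F_k,G_k,\delta_k)$-morphism for all $k<n$.
\item[(b)] If $\phi$ is an $(F_n,G_n,\delta_n)$-morphism on $E$, then
$\phi\otimes\id$ is a $(\cY_n,G_n,2^{-n})$-morphism.
\item[(c)] If a u.c.p.\ map $\phi$ from $E$ to a non-zero $C^*$-algebra is
multiplicative on $F_n$ with error at most $\delta_n$, then
$\|(\phi\otimes\id)(\Theta_n(z))\|>\|z\|-2^{-n}$ for $z\in\cY_{n-1}$.
\end{itemize}
At the $n$-th step, Proposition \ref{model} (3) gives $\Theta_n$ satisfying
the finitely many conditions in (a), and satisfying the inequality in (c),
with $2^{-n-1}$, for all non-zero representations.
Then (b) holds for large $F_n$ and small $\delta_n$, by approximation with
elementary tensors.
So does (c), since a sequence of counterexamples would give a unital
$*$-homomorphism violating the choice of $\Theta_n$.

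A \emph{coefficient system} $B$ is an increasing sequence
$B_0\subset B_1\subset\cdots$ of unital separable nuclear $C^*$-algebras with
trivial action, together with unital $*$-homomorphisms
$\iota_n:\cD_n\to B_n\cap B_{n-1}'$.
It determines u.c.p.\ maps
\[
\theta_n:E\otimes B_{n-1}\to E\otimes B_n,\qquad
\theta_n(x\otimes b)=(\id\otimes\iota_n)(\Theta_n(x))(1\otimes b).
\]
Their compositions give maps $\theta_{k,\infty}$ from $E\otimes B_k$ to
$\prod_n(E\otimes B_n)/\bigoplus_n(E\otimes B_n)$.
Let $L(B)$ be the closure of the union of their ranges.
If $a,a'\in L(B)$ are represented by $(x_n)$ and $(x'_n)$, then
$\theta_{n,\infty}(x_n)\to a$.
By (a), (b) and density,
\begin{equation}\label{defect}
\begin{split}
&\sup_{m>n}\|\Theta_{n,m}(x_nx_n')-\Theta_{n,m}(x_n)\Theta_{n,m}(x_n')\|\to0,\\
&\sup_{m>n}\|\Theta_{n,m}(g(x_n))-g(\Theta_{n,m}(x_n))\|\to0,
\end{split}
\end{equation}
where the norms are those of $E\otimes\cD_{n,m}\otimes B_n$.
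So $L(B)$ is a $G$-algebra.
It is a generalized inductive limit of nuclear algebras along u.c.p.\ maps,
and is therefore nuclear \cite[Section 5.1]{BK}.
A morphism of coefficient systems, that is, a compatible family of unital
$*$-homomorphisms respecting the $\iota_n$, induces a unital equivariant
$*$-homomorphism of the limits.

\begin{lem}\label{contract}
If a morphism $B\to B'$ consists of surjections with contractible kernels
$I_n$, then $L(B)\to L(B')$ is a $KK^G$-equivalence.
\end{lem}
\begin{proof}
The map is onto.
Its kernel $J$ consists of the elements of $L(B)$ with a representative in
$\prod_n(E\otimes I_n)$, and it contains $\theta_{n,\infty}(E\otimes I_n)$.
We must show that $J$ is $KK^H$-contractible for each finite subgroup $H$.

Let $(\sigma_n):J\to\prod_n(E\otimes I_n)$ be a completely positive
contractive lift, and let $(c_n^s)_{s\in[0,1]}$ be a homotopy from $0$ to
$\id_{I_n}$.
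Put $h_n^s=\theta_{n,\infty}\circ(\id\otimes c_n^s)\circ\sigma_n:J\to J$.
Since $c_n^s$ acts on a tensor factor not touched by $\Theta_{n,m}$,
\eqref{defect} shows that $h_n^s$ is asymptotically multiplicative and
equivariant, uniformly in $s$.
We have $h_n^0=0$ and $h^1_n\to\id$ pointwise.
After averaging over $H$ and appending a segment to the path, we may assume
that $h_n^s$ is $H$-equivariant and that $h_n^1=\id$.

Pass to a subsequence for which $h_{n+1}^{s'}\circ h_n^s$ is asymptotically
multiplicative, uniformly in $(s,s')\in[0,1]^2$.
This map is zero when $ss'=0$ and is the identity at $(1,1)$.
Restrict it to the segment from a point $z$ to $(1,1)$, and let $z$ move along
the axes from $(0,1)$ through $(0,0)$ to $(1,0)$.
This joins $h_n$ to $h_{n+1}$.
We get an $H$-equivariant completely positive contractive asymptotic morphism
$h_t:J\to CJ=C_0((0,1],J)$, $t\ge1$, with $\ev_1\circ h_t=\id$.
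Let
\[
J'=\{(a,f)\in J\oplus C_b([1,\infty),CJ)\mid\|f(t)-h_t(a)\|\to0\}.
\]
The projection $p:J'\to J$ is equivariantly semisplit and has contractible
kernel, so it is a $KK^H$-equivalence.
On the other hand, the maps $(a,f)\mapsto f(t)(1)$ converge to $p$ as
$t\to\infty$, and each of them factors through $CJ$.
Hence $[p]=0$, and $J$ is $KK^H$-contractible.
\end{proof}

Let $\cA$ be the limit for the system
$B_n=\cD_{0,n}=C([0,1]^n,\cZ^{\otimes n})$.
For the system $B_n=\cZ^{\otimes n}$ with $\iota_n=\ev_0$, the $\theta_n$ are
the natural inclusions.
By Lemma \ref{contract}, evaluation at the origin is thus a
$KK^G$-equivalence
\begin{equation}\label{origin}
\cA\to E\otimes\cZ^{\otimes\infty}.
\end{equation}

Given $0<\ep_n\le4^{-n}$, choose unital embeddings $j_n:C[0,1]\to\cZ$ such
that the measure $\tr\circ j_n$ has an atom of mass $1-\ep_n$ at $0$.
Let $A_0$ be the limit for the system $B_n=(\cZ\otimes\cZ)^{\otimes n}$ with
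$\iota_n=\id_\cZ\otimes j_n$.
We put
$\cM=\overline{M\otimes\cZ^{\otimes\infty}\otimes\cZ^{\otimes\infty}}$, where
the last factor contains the ranges of the $j_n$.

\begin{lem}\label{simple}
The algebra $A_0$ is simple and the natural map $\cA\to A_0$ is a
$KK^G$-equivalence.
The formula $\pi((x_n)_n)=\lim_n(q\otimes\id)(x_n)$, the limit being taken in
$\|\cdot\|_2$, extends to an equivariant isomorphism
$\pi:\overline{A_0}\to\cM$.
\end{lem}
\begin{proof}
Let $\phi$ be a non-zero representation of $A_0$ and put
$\phi_n=\phi\circ\theta_{n,\infty}|E$.
The range of $\phi_n$ commutes with the simple nuclear algebra $\phi(B_n)$, so
$\|\phi(\theta_{n,\infty}(z))\|=\|(\phi_n\otimes\id)(z)\|$ for
$z\in E\otimes B_n$.
Fix $k\ge1$, identify $B_k$ with $\cZ$, and regard $y_i$ as an element of
$E\otimes B_k$.
The map $B_k\otimes\cD_{k,n}\to B_n$ is injective.
Hence (a) and (c) give, for large $n$,
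\[
\|\phi(\theta_{k,\infty}(y_i))\|=\|(\phi_n\otimes\id)(\Theta_{k,n}(y_i))\|
>\|\Theta_{k,n-1}(y_i)\|-2^{-n}\ge\|\theta_{k,\infty}(y_i)\|-2^{-n}.
\]
Thus $\phi$ is isometric, and $A_0$ is simple.

Put $j_n^s(a)=j_n(a(s\,\cdot))$.
The family $(\id\otimes j_n^s)_{s\in[0,1]}$ makes $C([0,1],B_n)$ a coefficient
system.
Its limit receives a map from $\cA$, and by Lemma \ref{contract} its
evaluations at $0$ and $1$ are $KK^G$-equivalences onto
$E\otimes(\cZ\otimes\cZ)^{\otimes\infty}$ and $A_0$.
The composite from $\cA$ to the first of these is an equivalence by
\eqref{origin}.
So $\cA\to A_0$ is one as well.

For a contraction $x\in E\otimes B_{n-1}$ we have
$\|(q\otimes\id)(\theta_n(x)-x)\|_2\le2\ep_n^{1/2}$, because
$\Theta_n(\cdot)(0)$ is the inclusion.
These bounds are summable.
So $\pi:A_0\to\cM$ is a well-defined equivariant embedding, and the image of
the unit ball is $\|\cdot\|_2$-dense in the unit ball.
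It remains to see that every $\tau\in T(A_0)$ comes from $T(M)$.
Put $\tau_n=\tau\circ\theta_{n,\infty}|E$.
Since $B_n$ has a unique trace,
$\tau\circ\theta_{n,\infty}=\tau_n\otimes\tr$.
Hence $\tau_{n-1}=(\tau_n\otimes\tr\circ\iota_n)\circ\Theta_n$ and
$\|\tau_{n-1}-\tau_n\|\le2\ep_n$.
The norm limit of the $\tau_n$ is tracial by (a), so it equals $\tau'\circ q$
for some $\tau'\in T(M)$.
For $a=(x_n)_n\in A_0$ we get
$\tau(a)=\lim_n(\tau_n\otimes\tr)(x_n)=(\tau'\otimes\tr)(\pi(a))$.
\end{proof}

Convergence in $\|\cdot\|_2$ does not by itself determine the $KK^G$-class of
$\pi$.
We control this class by using the fact that $\cA$ does not depend on the
numbers $\ep_n$, which may therefore be chosen last.

\begin{thm}\label{relative}
Let $M$, $C$, $e$ and $\rho$ be as in Proposition \ref{model}, and suppose
that $C$ satisfies the UCT.
There are a classifiable $G$-algebra $A=A_0\otimes\cZ_G$, an invertible
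$\kappa\in KK^G(C,A)$ and an equivariant isomorphism
$\pi:\overline A\to\overline{M\otimes\cZ\otimes\cZ_G}$ such that
\[
\kappa\circ e=[1_A]\quad\text{and}\quad[\pi|A]\circ\kappa=\rho\otimes1 .
\]
\end{thm}
\begin{proof}
Put $Y_k=C([0,1]^k,M\otimes\cZ^{\otimes\infty})$ for $k\ge0$, and let
$I_k\subset Y_k$ be the ideal of functions vanishing at the origin.
For $a=(x_n)_n\in\cA$, the restrictions of $(q\otimes\id)(x_n)$ to
$[0,1]^k\times\{0\}$ converge in norm to an element $\varpi_k(a)\in Y_k$.
We obtain two equivariant $*$-homomorphisms $\cA\to\prod_kY_k$, namely
$\varpi=(\varpi_k)_k$ and the constant one $\varpi'=(\varpi_0)_k$.
They agree modulo $\prod_kI_k$.
Choose a separable invariant subalgebra $J_0\subset\prod_kI_k$, stable under
multiplication by the constants $Y_0$, such that $J_0+Y_0$ contains both
ranges.
By split exactness, $[\varpi]-[\varpi']$ is the image of some
$d\in KK^G(\cA,J_0)$.

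Each $I_k$ is contractible, and $K$-theory commutes with products of stable
algebras \cite[Section 2.7]{WY}.
So $\prod_k(I_k\otimes\K)$ has a separable invariant subalgebra
$J\supset J_0\otimes e_{11}$ with $K_*(J)=0$.
By a diagonal argument there are integers $n_k$ such that
\[
J\subset\prod_kM_{n_k}(I_k)+\bigoplus_k(I_k\otimes\K).
\]
Now choose $\ep_k\le4^{-k}$ with $\sum_{k\ge1}n_k\ep_k\le1$, and form $A_0$
and $\pi$.

Let $\cR\subset\cM$ be the II$_1$ factor generated by the last tensor factor.
It is fixed by $G$.
Let $p_n\in\cR$ be the spectral projection of $j_n$ at $0$, and put
\[
r_0=\prod_{n\ge1}p_n,\qquad r_k=(1-p_k)\prod_{n>k}p_n\quad(k\ge1).
\]
Then $\sum_kr_k=1$ and $\tr(r_k)\le\ep_k$ for $k\ge1$.
Write $j:Y_k\to\cM$ for $\id\otimes j_1\otimes\dots\otimes j_k$.
Its range commutes with $r_k$.
So $\Lambda_0((y_k)_k)=\sum_kr_kj(y_k)$ is an equivariant $*$-homomorphism
$\prod_kY_k\to\cM$.
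On $r_k$ all coordinates after the $k$-th are zero, and therefore
\[
\pi|\cA=\Lambda_0\circ\varpi,\qquad\varpi_0\otimes1=\Lambda_0\circ\varpi' .
\]

Choose partial isometries $v_{k,i}\in\cR\otimes\K$ ($k,i\ge1$) with mutually
orthogonal ranges such that $v_{k,i}^*v_{k,i}=v_{k,1}=r_k\otimes e_{11}$.
Since $\sum n_k\ep_k\le1$, we can arrange $v_{k,i}\in M_2(\cR)$ for
$i\le n_k$.
Then
\[
\Lambda((y_k)_k)=\sum_k\sum_{i,l}v_{k,i}\,(j(y_{k,il})\otimes e_{11})\,v_{k,l}^*
\]
converges in $\|\cdot\|_2$ inside $M_2(\cM)$ on $\prod_kM_{n_k}(I_k)$, and in
norm on $\bigoplus_k(I_k\otimes\K)$.
It defines an equivariant $*$-homomorphism $J\to\cM\otimes\K$ extending
$\Lambda_0|J_0$.
Hence $[\pi|\cA]-[\varpi_0\otimes1]=[\Lambda_0|J_0]\circ d$ factors through
$J$.

The algebra $\cA$ is $KK$-equivalent to $C$, so $KK^G(\cA,J\otimes S)=0$ by
Lemma \ref{vanish}.
By \eqref{StoR}, $\pi|\cA$ and $\varpi_0\otimes1$ have the same class as maps
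into $\overline{M\otimes(\cZ\otimes\cZ)^{\otimes\infty}\otimes\cZ_G}$.
Let $\kappa$ be the composite of $\kappa_0$ with the unital equivalences
\[
E\to E\otimes\cZ^{\otimes\infty}\leftarrow\cA\to A_0\to A_0\otimes\cZ_G=A .
\]
Under these, $\varpi_0$ corresponds to $q\otimes1$.
So $\kappa$ and $\pi\otimes\id$ have the required properties, and $A$
satisfies the UCT because $C$ does.
\end{proof}

\section{Enlargements}

Our next aim is to replace a class in $KK^G(C,\overline M)$ by a class with
values in a classifiable algebra.

\begin{df}
Let $M$ be a classifiable $G$-algebra.
An \emph{enlargement} of $M$ is a $\cQ$-stable classifiable invariant
subalgebra $M'\subset\overline{M\otimes N}$ containing $M\otimes1$, where $N$
is a classifiable $G$-algebra with unique trace, such that every trace of $M'$
has the form $\tau\otimes\tr$ and $\overline{M'}=\overline{M\otimes N}$.
\end{df}

The closure of the union of a sequence of successive enlargements is again an
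enlargement.
We identify all the trace simplices involved with $T=T(M)$.

\begin{lem}\label{crossed}
Let $L$ and $U$ be classifiable $G$-algebras with unique trace, and let
$\theta_0:L\to L\otimes U$ be a unital equivariant embedding.
Let $W\in\overline{M\otimes L\otimes U}$ be a unitary such that
$Wg(W^*)\in M\otimes L\otimes U$ for all $g$, and such that
$\theta=\Ad W\circ(\id\otimes\theta_0)$ maps $M\otimes L$ into
$M\otimes L\otimes U$.
Then there is an enlargement of $M$ which contains $M\otimes L\otimes U$ and a
unitary $\lambda$ with $\Ad\lambda|M\otimes L=\theta$.
\end{lem}
\begin{proof}
Put $N_1=L\otimes U^{\otimes\N}$.
Together with the shift, $\theta_0$ defines an equivariant endomorphism of
$N_1$.
It extends to an equivariant automorphism $\sigma$ of the stationary inductive
limit $N_2\supset N_1$.
Let $\nu$ be an automorphism of $\cQ$ with the Rohlin property, and put
$N_3=(N_2\otimes\cQ)\rtimes_{\sigma\otimes\nu}\Z$, with $G$ fixing the
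implementing unitary $\lambda_0$.
Recall that the crossed product of a unital simple algebra by a Rohlin
automorphism is simple and that its traces factor through the conditional
expectation.
So $N_3\otimes\cQ$ is classifiable with unique trace.

Put $\lambda=W\lambda_0\in\overline{M\otimes N_3}$.
Then $\Ad\lambda$ extends $\theta$ and maps $M\otimes N_1$ into itself.
The closure $M_2$ of $\bigcup_n\lambda^{-n}(M\otimes N_1)\lambda^n$ is simple
and nuclear, satisfies the UCT, and has trace simplex $T$.
The same is true of
\[
M_3=C^*(M\otimes N_1\otimes\cQ,\lambda)\cong(M_2\otimes\cQ)\rtimes\Z .
\]
This algebra is invariant, since $g(\lambda)=g(W)W^*\lambda$.
Its completion contains $W$, hence $\lambda_0$, hence $M\otimes N_3$.
So $M_3\otimes\cQ$ is the desired enlargement.
\end{proof}

The unitaries $W$ will be assembled along towers.
Let $|g|_k$ be the word length with respect to $G_k$, which is infinite
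outside the subgroup generated by $G_k$.
Put
\[
h_k(g)=\bigl(1-2^{-k}(|g|_k-1)_+\bigr)_+,\qquad
K_k=\{g\in G\mid|g|_k\le2^k+1\}.
\]
Let $U_0=\cQ\otimes\cQ^{\otimes G}$.
Choose mutually orthogonal projections $d_k\in\cQ$ of trace $4^{-k}$, and
non-zero projections $s_k\in\cQ^{\otimes G}$ whose translates by $K_k$ are
mutually orthogonal.
For $s_k$ one can take a non-trivial projection at the place $1$ times its
complement at all other places of $K_k^{-1}K_k$.
Put $p_k=d_k\otimes s_k$.
The translates of $p_k+p_{k+1}$ by $K_k$ are mutually orthogonal.

Let $B$ be a classifiable $G$-algebra.
Suppose that $W_k:[0,1]\to B\otimes U_0$ are paths of unitaries such that
\begin{equation}\label{paths}
W_k(0)=1,\quad\Lip(W_k)\le2\pi,\quad
W_k(s)-1\in B\otimes(p_k+p_{k+1})U_0(p_k+p_{k+1}).
\end{equation}
Then
\[
W_k^\sharp=1+\sum_{g\in K_k}g\bigl(W_k(h_k(g))-1\bigr)
\]
is a block diagonal unitary.
Comparing blocks, we see that $\|g(W_k^\sharp)-W_k^\sharp\|\le2\pi\cdot2^{-k}$
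for $g\in G_k$.
Also $\|W_k^\sharp-1\|_2\le4\cdot2^{-k}$.
Hence
\begin{equation}\label{product}
W=W_1^\sharp W_2^\sharp\cdots\in\overline{B\otimes U_0}\quad\text{exists, and}
\quad Wg(W^*)\in B\otimes U_0\quad\forall g\in G.
\end{equation}

In the next two proofs $L=L_0^{\otimes G}$ for a suitable $L_0$, which is
identified with the factor at the place $1$.
We fix increasing finite sets $F_k\subset M$ and $F_k'\subset L_0$ whose
unions are dense in the unit balls.

\begin{lem}\label{kill}
Let $M$ be a $\cQ$-stable classifiable $G$-algebra.
Let $x$ be an element of $\Ka(M)$, or an element of $K_0(M)$ with $\hat x=0$.
Then $x$ becomes zero in some enlargement of $M$.
\end{lem}
\begin{proof}
Let $i\in\{0,1\}$ be the degree of $x$.
Let $L_0$ be a $\cQ$-stable classifiable algebra with unique trace such that
$K_*(L_0)=\Q[1]\oplus\Q y$, where $y$ has degree $i$, and $\hat y=0$ if $i=0$.
Note that $\Ka(L_0)=K_1(L_0)$.
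By Theorem \ref{class} there are unital embeddings $\omega:L_0\to\cQ$ and
$\sigma:L_0\to L_0$ sending $y$ to $0$ and to $2y$.

Choose a homomorphism $\ell:K_i(M\otimes L_0)\to\Q$ which vanishes on $K_i(M)$
and has $\ell(1\otimes y)=1$.
Put $\xi=\ell(\cdot)x$, regarded as a map on $K_0$ or on $\Ka$.
Let $\psi_0=\id\otimes\omega$.
For $k\ge1$, Theorem \ref{class} gives a unital embedding
$\psi_k:M\otimes L_0\to M\otimes\cQ$ whose invariant is that of $\psi_0$ plus
$2\tr(p_k)^{-1}\xi$.
On $M$ it is approximately unitarily equivalent to $\psi_0$, so we may assume
\begin{equation}\label{close}
\|\psi_k(m)-m\otimes1\|<2^{-k}\quad\forall m\in K_k^{-1}F_k .
\end{equation}

Put $V=(\cQ\otimes\cQ)^{\otimes G}$ and $B=M\otimes V\otimes M_2$.
At each place, $\omega$ and $\psi_k$ are understood to take values in the
first copy of $\cQ$.
Let $\tilde\psi_k=\psi_k\otimes\omega^{\otimes(G\setminus\{1\})}:
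M\otimes L\to M\otimes V$ and $r_k=e_{11}\otimes p_k$.
Define $\phi_k:M\otimes L\to B\otimes U_0$ by
\[
\phi_k=\sum_{g\in K_k}(g\circ\tilde\psi_k\circ g^{-1})\otimes g(r_k)
+\tilde\psi_0\otimes\Bigl(1-\sum_{g\in K_k}g(r_k)\Bigr).
\]
Then $\phi_k\to\tilde\psi_0\otimes1$ pointwise in $\|\cdot\|_2$, and
$\|\phi_k(m)-m\|<2^{-k}$ for $m\in F_k$.
On the factor $g(L_0)$, the map $\phi_k$ differs from $\tilde\psi_0\otimes1$
only in the corner $g(r_k)$.
In particular $\phi_k$ sends $1\otimes y$ to $x$.

Let $U_k$ be the corner of $U_0$ given by $p_k+p_{k+1}$.
The unital embeddings
\[
\psi_0\otimes p_k+\psi_{k+1}\otimes p_{k+1}\quad\text{and}\quad
\psi_k\otimes p_k+\psi_0\otimes p_{k+1}
\]
of $M\otimes L_0$ in $M\otimes\cQ\otimes U_k$ have the same invariant, namely
that of $\psi_0$ plus $2\tr(p_k+p_{k+1})^{-1}\xi$.
So a unitary $v_k$ conjugates the first to the second within $2^{-k}$ on
$K_k^{-1}F_k\cup F_k'$.
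We may take $v_k\in M\otimes M_n\otimes U_k$ for a unital $M_n\subset\cQ$.
By \eqref{close}, $v_k$ commutes with $K_k^{-1}F_k$ within $3\cdot2^{-k}$.

Let $\tilde v_k=e_{11}\otimes v_k+1-r_k-r_{k+1}$.
Let $z$ be a path of unitaries in $\cQ\otimes\cQ\otimes M_2$, at the place
$1$, with $\Lip(z)\le\pi$, from $1$ to the tensor product of the flip unitary
of $M_n\otimes M_n$ with $e_{12}+e_{21}$.
The path
\[
W_k(s)=\tilde v_k\,z(s)\,\tilde v_k^*\,z(s)^*
\]
satisfies \eqref{paths} and commutes with $K_k^{-1}F_k$ within
$6\cdot2^{-k}$.
Under $p_k+p_{k+1}$, the unitary $W_k(1)$ is the diagonal matrix with entries
$v_k$ and $v_k'^*$, where $v_k'$ is $v_k$ moved to the second copy of $\cQ$.
The unitary $v'_k$ commutes with $\omega(L_0)$.

It follows that
\[
\|\Ad W_k^\sharp(\phi_{k+1}(a))-\phi_k(a)\|\le8\cdot2^{-k}
\]
for $a\in F_k$ and for $a\in g(F_k')$ with $g\in G_k$.
For $a\in F_k$, both $\phi_k(a)$ and $\phi_{k+1}(a)$ are close to $a$, which
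almost commutes with every block of $W_k^\sharp$.
For $a\in g(F'_k)$, the blocks at places other than $g$ commute with
$\phi_{k+1}(a)$, and the block at $g$ is $g(W_k(1))$.
Hence $\Ad(W_1^\sharp\cdots W_k^\sharp)\circ\phi_{k+1}$ converges pointwise in
norm.
Its limit is $\Ad W\circ(\tilde\psi_0\otimes1)$, with $W$ as in
\eqref{product}, and it sends $1\otimes y$ to $x$.

Apply Lemma \ref{crossed} with $U=V\otimes M_2\otimes U_0\otimes M_2$, the
embedding $\theta_0=\omega^{\otimes G}\oplus\sigma^{\otimes G}$ and the
unitary $W\oplus1$, the sums being diagonal in the last $M_2$.
The resulting $\theta$ sends $1\otimes y$ to
$\frac12(x+2(1\otimes y))=1\otimes y+\frac12x$.
Since $\theta$ is implemented by a unitary in the enlargement, $x$ vanishes
there.
\end{proof}

\begin{lem}\label{add}
Let $M$ be a $\cQ$-stable classifiable $G$-algebra and let $f\in\Aff(T)$.
There are an enlargement $M'$ and $x\in K_0(M')$ with $\hat x=f$.
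\end{lem}
\begin{proof}
Applying Lemma \ref{kill} to a countable dense subset of the first group in
\eqref{Thomsen}, we may assume that the image of $K_0(M)$ is dense in
$\Aff(T)$.
Then $M$ has real rank zero \cite{R}, and so it has tracial rank zero by
classification.
Consequently there is $\delta_k>0$ such that every $x\in K_0(M)$ with
$0<\hat x<\delta_k$ is the class of a projection commuting with
$K_k^{-1}F_k$ within $2^{-k}$.
Indeed, take matrix units $(f_{il})_{i,l\le d}$ in $M$ whose unit almost
commutes with this finite set and compresses it almost into their span.
If $\hat x$ is small, there is a projection $p\le f_{11}$ of class $x/d$, and
$\sum_if_{i1}pf_{1i}$ has the required property.

Let $L_0$ be the crossed product of the universal odometer, with implementing
unitary $u$.
Its eigenfunctions give unitaries $w_k\in L_0$ of finite order and integers
$n_k\to\infty$ such that $w_kuw_k^*=e^{2\pi i/n_k}u$ and $w_k$ commutes with
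$F_k'$ within $2^{-k}$.
Put $t_k=\tr(p_k)/n_k\in\Q$.
Adding a rational constant to $f$ and multiplying by a rational number, we may
assume $0<f<t_1\delta_1$.
By density we can choose inductively $x_k\in K_0(M)$ such that $\hat x_k>0$ and
\[
0<f-\sum_{l\le k}t_l\hat x_l<\min\{t_{k+1}\delta_{k+1},2^{-k}\}.
\]
Then $\hat x_k<\delta_k$, so $x_k$ is the class of a projection $e_k$ as above.

Join $1$ to $w_k$ by a path $w_k(s)$ with Lipschitz constant at most $\pi$,
and put
\[
W_k(s)=1+e_k\otimes(w_k(s)-1)\otimes p_k\in M\otimes L\otimes U_0 .
\]
The unitary $W_k^\sharp$ commutes within $2\cdot2^{-k}$ with $F_k$ and with
$g(F_k')$ for $g\in G_k$.
So $\Ad W$ maps $M\otimes L$ into $M\otimes L\otimes U_0$, and Lemma
\ref{crossed} applies with $\theta_0=\id\otimes1$.
We have
\[
WuW^*=u\exp(2\pi ia),\qquad a=\sum_kn_k^{-1}e_k\otimes1\otimes p_k,
\]
and $\tau(a)=f(\tau)$ for $\tau\in T$.
In the enlargement $M'$, the unitary $\exp(2\pi ia)=u^*\lambda u\lambda^*$ is
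a commutator.
Its de la Harpe-Skandalis determinant \cite{HS} therefore vanishes, which
means that $f$ is in the image of $K_0(M')$.
\end{proof}

\begin{prop}\label{factor}
Let $M$ be a classifiable $G$-algebra and $C$ a separable $G$-algebra with the
UCT.
Let $e\in KK^G(\C,C)$ and $\rho\in KK^G(C,\overline M)$ satisfy
$\rho\circ e=[1_{\overline M}]$.
There are an enlargement $M'$ with an outer action and
$\rho'\in KK^G(C,M')$ such that $\rho'\circ e=[1_{M'}]$ and the image of
$\rho'$ in $KK^G(C,\overline{M'})$ is $\rho\otimes1$.
\end{prop}
\begin{proof}
We first observe that $K_1(\overline M)\to K_1(\overline{M\otimes\cQ})$ is
zero.
Let $u$ be a unitary over $\overline M$, and let $v\in\cQ$ be a unitary whose
distribution is Haar measure.
Then $u\otimes1$ is homotopic to $u\otimes v$, which has Haar distribution for
every $\tau\in T$.
So bounded continuous approximations to the argument function, applied to
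$u\otimes v$, converge in $\|\cdot\|_2$, and $u\otimes v$ is an exponential.

We construct successive enlargements $M_1=M\otimes\cQ\subset M_2\subset\cdots$
and increasing separable invariant subalgebras $P_n$ with
$M_n\subset P_n\subset\overline{M_n}$.
Choose $P_1$ so that $\rho\otimes1$ comes from some $\rho_1\in KK^G(C,P_1)$
with $\rho_1\circ e=[1]$.
Call an element of $K_*$ null if it lies in $K_1$, or lies in $K_0$ and
vanishes on $T$.
By countably many applications of Lemmas \ref{kill} and \ref{add}, there is an
enlargement $M_{n+1}$ of $M_n\otimes\cQ$ in which all null elements of
$K_*(M_n)$ vanish, and such that the image of $K_0(M_{n+1})$ in $\Aff(T)$
contains that of $K_0(P_n)$.
The null elements of $K_*(P_n)$ vanish in $\overline{M_{n+1}}$, by the
observation above and the comparison of projections.
Choose $P_{n+1}$ so large that they vanish there.

Let $M_\infty\subset P_\infty$ be the closures of the unions.
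Both have $K_1=0$, and their $K_0$-groups embed in $\Aff(T)$ with the same
image.
By Lemma \ref{vanish}, the inclusion
$M_\infty\otimes S\subset P_\infty\otimes S$ is bijective on $KK^G(C,\cdot)$
and on $KK^G(\C,\cdot)$.
So $\rho_1\otimes1$ lifts to a class in $KK^G(C,M_\infty\otimes S)$ whose
composite with $e$ is $[1]$.
Let $\rho'$ be its image in $M'=M_\infty\otimes U_S\otimes\cZ_G$.
As $P_\infty\otimes S\subset\overline{M'}$, the proof is complete.
\end{proof}

\section{The range of the invariant}

We begin with the action on traces.
The random tiling by independent labels used below is a familiar device from
the ergodic theory of amenable groups.

\begin{thm}\label{simplex}
Let $G$ act by affine homeomorphisms on a non-empty metrizable Choquet simplex
$T$.
There is a strongly outer action of $G$ on a unital simple
infinite dimensional AF algebra $M$ such that $T(M)$ is equivariantly affinely
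homeomorphic to $T$.
\end{thm}
\begin{proof}
Let $Y=\{0,1\}^\N$, let $p:Y\to T$ be a continuous surjection, and let $G$ act
on $X=Y^G$ by $(hx)(g)=x(h^{-1}g)$.
For $\tau\in T$ choose $x_\tau\in X$ with $p(x_\tau(g))=g^{-1}\tau$.
For a finite set $K\subset G$, put
\[
b_K(x)=\frac1{|K|}\sum_{g\in K}g\,p(x(g))\in T,
\]
and let $b_K^*:\Aff(T)\to C(X,\R)$ be the dual map.
We have $b_K(hx_\tau)=h\tau$ and $h\,b_K(h^{-1}x)=b_{hK}(x)$.

Let finite sets $F\subset C(X,\R)$, $F'\subset\Aff(T)$ and $\ep>0$ be given.
We claim that there are a unital positive map $a:C(X,\R)\to\Aff(T)$, an
arbitrarily left invariant finite set $K$, a Cantor probability space $\Omega$
with $C(\Omega)$ embedded trace-preservingly in $\cQ$, and a continuous
equivariant map $\Phi:X\times\Omega^G\to X$ such that
\begin{itemize}
\item[(i)] $\|a(b_{K''}^*(f))-f\|<\ep$ for $f\in F'$ and all finite $K''$,
\item[(ii)] $\|\int f(\Phi(\cdot,\omega))\,d\omega-b_K^*(a(f))\|<\ep$ for
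$f\in F$,
\item[(iii)] $\Phi(x,\cdot)$ is onto for every $x\in X$.
\end{itemize}
We may assume that the functions in $F$ depend only on the coordinates in a
finite set $\Delta\ni1$.
Let $\delta>0$ be small, and choose a finite set $K'$ with
$|\bigcap_{g\in\Delta}gK'|>(1-\delta)|\Delta K'|$.
Since $T$ is a simplex, \cite{LL} gives finitely many $\tau_j\in T$ and
positive $f_j\in\Aff(T)$ with $\sum_jf_j=1$ such that
$|\sum_jf_j(\tau)f(h\tau_j)-f(h\tau)|<\ep$ for all $f\in F'$, $h\in K'$ and
$\tau\in T$.
Then (i) holds for
\[
a(f)(\tau)=\frac1{|K'|}\sum_{h\in K'}\sum_jf_j(h^{-1}\tau)f(hx_{\tau_j}).
\]
Take $K$ so invariant that
$\sum_j|f_j(b_K(h^{-1}x))-f_j(h^{-1}b_K(x))|<\delta$ for $h\in K'$ and
$x\in X$.

A point of $\Omega$ consists of four independent labels $(\xi,\eta,\zeta,y)$.
Here $\xi$ and $\eta$ are uniform in large finite ordered sets,
$\zeta\in\{0,1\}$ equals $1$ with a small positive rational probability, and
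$y$ is uniform in $Y$.
Choose a locally constant function $J(x,\eta)$ such that the law of
$J(x,\cdot)$ is within $\delta$ of $(f_j(b_K(x)))_j$ in $\ell^1$.
For $\omega=(\xi_g,\eta_g,\zeta_g,y_g)_g\in\Omega^G$, let $h(g)$ be the element
of $gK'$ with the smallest label $\xi$, ties being broken by a fixed order on
$K'$.
Put $j(g)=J(h(g)^{-1}x,\eta_{h(g)})$ and
\[
\Phi(x,\omega)(g)=\begin{cases}
x_{\tau_{j(g)}}(h(g)^{-1}g)&\text{if }\zeta_g=0,\\
y_g&\text{if }\zeta_g=1.\end{cases}
\]
This map is continuous and equivariant, and (iii) is clear.
With probability at least $1-2\delta$, the labels $\zeta$ vanish on $\Delta$
and $h(\cdot)$ is constant on $\Delta$.
In that case $\Phi(x,\omega)$ agrees on $\Delta$ with
$h(1)x_{\tau_{j(1)}}$.
The law of $(h(1),j(1))$ is within $3\delta$ of
$(|K'|^{-1}f_j(h^{-1}b_K(x)))_{h,j}$.
This proves (ii).

Apply the claim repeatedly to get $a_k$, $K_{k+1}$ and $\Phi_k$, and put
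$b_k^*=b_{K_k}^*$.
Each $\Phi_k$ gives an equivariant embedding
$C(X)\to C(X)\otimes\cQ^{\otimes G}$.
Let $M_0$ be the resulting inductive limit of the algebras
$C(X)\otimes(\cQ^{\otimes G})^{\otimes k}$.
It is AF, and it is simple by (iii).
The space $\Aff(T(M_0))$ is the limit of copies of $C(X,\R)$ along the maps
$P_k(f)=\int f(\Phi_k(\cdot,\omega))\,d\omega$.
By (i) and (ii), we can choose the finite sets and the errors so that
$a_kb_k^*\approx\id$ and $b_{k+1}^*a_k\approx P_k$ form an approximate
intertwining.
Then $f\mapsto\lim_kP_{k,\infty}(b_k^*(f))$ is a unital order isomorphism of
$\Aff(T)$ onto $\Aff(T(M_0))$.
It is equivariant when $(K_k)$ is chosen to be a F{\o}lner sequence.
Put $M=M_0\otimes\cQ^{\otimes G}$.
\end{proof}

Every classifiable $G$-algebra $A$ gives a factorization
$\C\to A\to\overline A$ of the unit.
We now show that all factorizations in $KK^G$ arise in this way.

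\begin{thm}\label{range}
Let $G$ be a countable amenable group, $M$ a classifiable $G$-algebra and $C$
a separable nuclear $G$-algebra satisfying the UCT.
Let $e\in KK^G(\C,C)$ and $\rho\in KK^G(C,\overline M)$ satisfy
$\rho\circ e=[1_{\overline M}]$.
Then there are a strongly outer action of $G$ on a classifiable algebra $A$,
an invertible $\kappa\in KK^G(C,A)$ and a cocycle conjugacy
$\pi:\overline A\to\overline{M\otimes\cZ_G}$, inducing an equivariant affine
homeomorphism $T(M)\to T(A)$, such that
\[
\kappa\circ e=[1_A]\quad\text{and}\quad[\pi|A]\circ\kappa=\rho\otimes1 .
\]
One can take $A$ of the form $A_0\otimes\cZ_G$.
If $\cZ_G$ in the target is replaced by a suitable classifiable $G$-algebra
$N$ with unique trace, then $\pi$ can be taken equivariant.
\end{thm}
\begin{proof}
Apply Proposition \ref{factor}, and then Theorem \ref{relative} to $M'$ and
$\rho'$.
This proves the version with an equivariant isomorphism
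$\overline A\to\overline{M\otimes N}$, where $N$ has $\cZ_G$ as a tensor
factor.

The actions on $\overline N$ and on $\cR=\overline{\cZ_G}$ are outer actions
on the hyperfinite II$_1$ factor.
By Ocneanu's theorems \cite{O}, there is a cocycle conjugacy
$(\theta,v):\overline N\to\cR$, and the cocycle $v$ is a coboundary in the
tracial ultrapower $\cR^\omega$.
The inclusion $\cR\subset\cR^\omega$ is bijective on $K_*$.
So $[v]\otimes1=[1]$ in $KK^G(\C,\cR\otimes S)$, by Lemma \ref{vanish}.
In view of \eqref{StoR}, the cocycle conjugacy
\[
\id\otimes(\theta,v)\otimes\id:\overline{M\otimes N\otimes\cZ_G}\to
\overline{M\otimes\cZ_G\otimes\cZ_G}\cong\overline{M\otimes\cZ_G}
\]
sends $\rho\otimes1$ to $\rho\otimes1$.
It remains to replace $A$ by $A\otimes\cZ_G$.
\end{proof}

\begin{rem}
We explain the relation to \cite{Ga}.
Let $A$ and $B$ be classifiable with strongly outer actions.
Gardella shows that every equivariant affine homeomorphism $T(B)\to T(A)$ is
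induced by a cocycle conjugacy $\pi:\overline A\to\overline B$.
His Theorem A states that $A$ and $B$ are cocycle conjugate if and only if,
for some such $\pi$, there is a unit-preserving invertible $x\in KK^G(A,B)$
which agrees with $[\pi|A]$ in
$\varinjlim_n\overline{B\otimes\cZ_G^{\otimes n}}$.
This inductive limit is contained in
$\overline{B\otimes\cZ_G^{\otimes\infty}}$, so Theorem \ref{range} also covers
pairings with values in it.

If $(A,\kappa,\pi)$ and $(A',\kappa',\pi')$ both satisfy the conclusion of
Theorem \ref{range}, then his theorem applies to $\pi'^{-1}\circ\pi$ and
$\kappa'\circ\kappa^{-1}$.
Thus $(M,C,e,\rho)$ determines the action up to cocycle conjugacy.
Conversely, every strongly outer action on a classifiable $B$ is obtained from
$M=C=B$ with the unit and the inclusion, since $B$ is cocycle conjugate to
$B\otimes\cZ_G$ \cite[Corollary B]{Ga}.
The classification in \cite{Ga} also applies to amenable actions of
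non-amenable groups with the Haagerup property.
We do not determine the range in that case.
\end{rem}

\begin{cor}
Let $A$ be $\cZ$ or an infinite dimensional UHF algebra.
Every outer action of a countable amenable group on $A\otimes\cO_\infty$ is
cocycle conjugate to $\alpha\otimes\id$ for a strongly outer action $\alpha$
on $A$.
\end{cor}
\begin{proof}
Let $C$ be $A\otimes\cO_\infty$ with the given action and let $e=[1_C]$.
The cone of $e$ satisfies the UCT and has torsion $K$-groups.
By Lemma \ref{vanish} there is $\rho\in KK^G(C,\cQ\otimes S)$ with
$\rho\circ e=[1]$.
Using \eqref{StoR}, apply Theorem \ref{range} with $M=\cQ\otimes\cZ_G$.
The resulting algebra has a unique trace and the pointed $K$-theory of $A$, so
it is isomorphic to $A$.
Now use Theorem \ref{GS} (3).
\end{proof}

\section{Trace-fixing actions and $\Z^2$-actions on AF algebras}

Suppose that $G$ fixes every trace of $A$.
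Composing traces with the conditional expectation gives a homomorphism
$R_A:K_0(A\rtimes G)\to\Aff(T(A))$.
For a class $x$ in $KK^G$, we write $x_*$ for the induced map on $K_0$ of the
crossed products.
Let $\tau_G:K_0(C^*(G))\to\R$ be given by the canonical trace.

\begin{cor}\label{fixing}
Let $G$ be torsion-free, $C$ a separable nuclear $G$-algebra with the UCT,
$e\in KK^G(\C,C)$, and $T$ a non-empty metrizable Choquet simplex.
Let $R:K_0(C\rtimes G)\to\Aff(T)$ be a homomorphism with
$R\circ e_*=\tau_G(\cdot)1$.
Then there are a classifiable $G$-algebra $A=A_0\otimes\cZ_G$, with
$T(A)=T$ fixed pointwise by $G$, and an invertible $\kappa\in KK^G(C,A)$ such
that $\kappa\circ e=[1_A]$ and $R_A\circ\kappa_*=R$.
\end{cor}
\begin{proof}
Let $V\subset\Aff(T)$ be a countable dense $\Q$-subspace containing $1$ and
the range of $R$.
By \cite{EHS} there is a unital simple AF algebra $M$ with $K_0(M)=V$ and
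$T(M)=T$.
Give it the trivial action.
The algebras $C^*(G)$ and $C\rtimes G$ satisfy the UCT
\cite[Section 9]{MN}.
Descent followed by the trivial representation therefore gives an isomorphism
\[
KK^G(C,M)\cong KK(C\rtimes G,M)\cong\Hom(K_0(C\rtimes G),V),
\]
and likewise for $\C$ in place of $C$.
The trivial representation agrees with $\tau_G$ on $K_0(C^*(G))$, by
\cite{HK} and Atiyah's $L^2$-index theorem.
So $R$ corresponds to a class $\rho$ with $R_M\circ\rho_*=R$ and
$\rho\circ e=[1_M]$.
Apply Theorem \ref{range} with $\pi$ equivariant, and evaluate
$[\pi|A]\circ\kappa=\rho\otimes1$ on the traces of the crossed products.
\end{proof}

From now on $G=\Z^2$, and $A$ is a unital simple infinite dimensional AF
algebra with dimension map $D_A(x)=\hat x$.
The group $\OrderExt(K_0(A),K_0(A),D_A)$ of \cite{KK} consists of the classes
of pairs $(\xi,R)$, where
\[
\xi:\quad0\to K_0(A)\overset{\iota}{\to}E_\xi\overset{q}{\to}K_0(A)\to0
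\]
is exact and $R:E_\xi\to\Aff(T(A))$ satisfies $R\circ\iota=D_A$.
Let $\phi$ be a uniformly outer $\Z^2$-action on $A$ which is locally
$KK$-trivial, that is, trivial on $K_0(A)$.
Two applications of the Pimsner-Voiculescu sequence give
\begin{equation}\label{PV}
0\to K_0(A)\to K_0(A\rtimes\Z^2)\to K_0(A)\to0 .
\end{equation}
Matui's invariant $[\phi]$ \cite[Definition 6.4]{M} is defined by the mapping
torus of the second generator, acting on the crossed product by the first.
Connes' Thom isomorphism and its trace formula \cite{Co} identify $[\phi]$
with the class of \eqref{PV} together with $R_A$, up to a sign independent of
$\phi$.
The sign plays no role below.

\begin{lem}\label{uniform}
If $A=A_0\otimes\cZ_G$ is a unital simple AF algebra, then its action is
uniformly outer.
\end{lem}
\begin{proof}
Given $g\ne1$, a contraction $a$, a non-zero projection $p$ and $n\in\N$, we
have to write $p$ as a sum of projections $f$ with $\|fag(f)\|$ small.
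Since $\cZ_G\cong\cZ_G^{\otimes\infty}$, we may assume $a,p\in A_0$, after a
small perturbation and an enlargement of the factor $A_0$.
Let $\delta>0$.
Consider open subsets of $[0,1]^G$ of the form
$\{x\mid x(1)\in I,\ x(g)\in I'\}$ with disjoint intervals $I$ and $I'$.
Each is disjoint from its translate by $g$.
Choose finitely many disjoint such sets $O_j$ of total measure more than
$1-\delta$, with $O_1$ of measure $1/4$.
The hereditary subalgebra generated by $p\otimes C_0(O_j)$ contains a
projection $p_j$ with $\tau(p_j)>(1-\delta)\tau(p)|O_j|$ for all $\tau$, and
$p_jag(p_j)=0$.
For small $\delta$, the projection $p_1$ dominates $n$ orthogonal copies of
$p_0=p-\sum_{j\ge1}p_j$.
Together with $p_0$ they form the diagonal of a copy of $M_{n+1}$.
Replace this diagonal by the projections $f$ onto the Fourier basis.
Then $f\le p_0+p_1$ and $\|p_0f\|\le(n+1)^{-1/2}$, so
$\|fag(f)\|\le2(n+1)^{-1/2}$.
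\end{proof}

\begin{thm}\label{Z2range}
Let $A$ be a unital simple infinite dimensional AF algebra.
The invariants $[\phi]$ of the uniformly outer, locally $KK$-trivial
$\Z^2$-actions on $A$ form exactly the subgroup
\[
\{[(\xi,R)]\mid q(b)=[1_A]\text{ and }R(b)=0\text{ for some }b\in E_\xi\}
\]
of $\OrderExt(K_0(A),K_0(A),D_A)$.
If $A$ has a unique trace, this subgroup is in bijection with the set of such
actions up to $KK$-trivial cocycle conjugacy.
\end{thm}
\begin{proof}
That $[\phi]$ lies in this subgroup is \cite[Remark 6.7]{M}, and the last
assertion follows from the first and \cite[Theorem 6.6]{M}.
So let $(\xi,R)$ and $b$ be given.

Write $K_0(C^*(G))=\Z[1]\oplus\Z\beta$, where $\beta$ is the Bott element, so
that $\tau_G(\beta)=0$.
The fundamental class of the dual torus is an element $\chi$ of
$KK^G(\C,\C)=KK(C^*(G),\C)$ with $\chi_*[1]=0$ and $\chi_*\beta=[1]$.
Choose a free resolution
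\[
0\to F_1\overset{d}{\to}F_0\overset{p}{\to}K_0(A)\to0,
\]
a lift $\tilde p:F_0\to E_\xi$ of $p$, and $\eta:F_1\to F_0$ with
$\tilde p\circ d=-\iota\circ p\circ\eta$.
Realize $F_i$ as $K_0(C_i)$, where $C_i$ is a countable direct sum of copies
of $\C$ with the trivial action.
On $K_0(C_i\rtimes G)=F_i\oplus F_i\beta$, the class
$d\otimes1+\eta\otimes\chi\in KK^G(C_1,C_0)$ induces the injective map
\[
x+y\beta\mapsto d(x)+\eta(y)+d(y)\beta .
\]
Its cokernel is identified with $E_\xi$ by
$x+y\beta\mapsto\iota(p(x))+\tilde p(y)$.

Let $C$ be a cone of this class.
It satisfies the UCT, and it can be taken nuclear by representing the class by
an equivariant extension of suspensions and stabilizations of $C_0$ and $C_1$.
Then $K_0(C)=K_0(A)$ with the trivial action, and $K_1(C)=0$.
By naturality, the sequence \eqref{PV} for $C$ is $\xi$.
Lift $b$ to $x_0+y_0\beta$, and let $e\in KK^G(\C,C)$ be the image of
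$y_0\otimes1+x_0\otimes\chi\in KK^G(\C,C_0)$.
Then $e_*[1]=\iota([1_A])$ and $e_*\beta=b$.
Hence $R\circ e_*=\tau_G(\cdot)1$.

Corollary \ref{fixing}, with $T=T(A)$, gives a classifiable $G$-algebra $A'$.
Since $R\circ\iota=D_A$, it has the Elliott invariant of $A$, and by Theorem
\ref{class} we may identify it with $A$.
The action is trivial on $K_0(A)$, it is uniformly outer by Lemma
\ref{uniform}, and \eqref{PV} together with $R_A$ is equivalent to $(\xi,R)$.
\end{proof}

\end{document}
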